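\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\Ends}{\operatorname{ends}}
\newcommand{\eps}{\varepsilon}

\title{Sensitivity oracles for weighted bipartite matching\\ via path restoration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an exact sensitivity oracle for minimum-weight perfect matching in bipartite graphs with real weights. For any fixed $f$ and $\eps>0$, it occupies $O(n^{4+\eps})$ space and reports the optimum after any $f$ vertex deletions and edge changes in $O(\log^2 n)$ time. It is built in $O(n^{7+\eps})$ time. No exponent depends on $f$. Earlier structures with this property needed at least linear query time, even for small integer weights. The result carries over to minimum-cost flows and to disjoint paths of minimum total length. The case of a single path is a distance sensitivity oracle for any fixed number of failures in a weighted directed graph. The main tool is a restoration lemma: there is a family of $O(n^{2+\eps})$ paths such that, after any $f$ vertex deletions, every shortest augmenting path is a concatenation of $O(1)$ of them.
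\end{abstract}

\section{Introduction}
Let $G$ be a bipartite graph with sides $L$ and $R$ of $n$ vertices each and real edge weights $\omega$. A \textsl{sensitivity oracle} for $G$ receives a list of at most $f$ changes and returns the minimum weight of a perfect matching in the changed graph. A change deletes a vertex, or inserts, deletes or reweights an edge. Every query refers to the original graph.

The problem contains that of \textsl{distance sensitivity oracles} (DSO), which report the distance from $s$ to $t$ when some vertices or edges have failed. Its additional difficulty is that a few changes create several long augmenting paths, and each of them can obstruct the others at many places.

The usual motivations for DSOs lead naturally to the more general problem. Reliable routing often uses several disjoint paths, which must be chosen again after a failure. In an assignment market, Vickrey prices are determined by the optimum without one participant \cite{Leonard}, and the marginal contribution of a coalition by the optimum without several.

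\subsection{Existing algorithms}
For distances under one failure, Demetrescu et al.\ \cite{DTCR} achieved $O(n^2\log n)$ space and $O(1)$ query time, and Bernstein and Karger \cite{BK} showed how to construct such an oracle in $\tilde O(mn)$ time on graphs with $m$ edges. Duan and Zhang \cite{DZ} reduced the space to $O(n^2)$ by partitioning shortest path trees. Duan and Pettie \cite{DP} handled two failures with $O(n^2\log^3 n)$ space and $O(\log n)$ query time.

For any fixed number of \emph{edge} failures in an \emph{undirected} graph, Duan and Ren \cite{DR} obtained $O(n^4)$ space and $O(1)$ query time. Dey and Gupta \cite{DG} obtained $\tilde O(n^2)$ space and polylogarithmic query time for polynomially bounded weights. In directed graphs, the algebraic oracle of van den Brand and Saranurak \cite{BS} has query time at least linear in $n$. Harada and Terao \cite{HT} obtain constant query time after $O(n^{f+2})$ preprocessing, for $f\ge2$.

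For weighted matching, one can tabulate all answers in $n^{\Theta(f)}$ space, or repair the matching by $O(f)$ shortest path computations \cite{KSD,MSYY}. Choudhary, Kumar and Saggi \cite{CKS} recently gave an algebraic oracle for minimum-cost factors, which include perfect matchings. For fixed $f$ and integer costs bounded by $W$, it has $\tilde O(Wn^3)$ space and $\tilde O(Wn)$ query time. We know of no earlier matching oracle for general weights that has sublinear query time and a space exponent independent of $f$.

\subsection{Our contributions}
\begin{thm}\label{main}
Fix $f\ge1$ and $\eps>0$. Every bipartite graph with $n$ vertices per side and real weights has a data structure of size $O(n^{4+\eps})$ that, given at most $f$ changes, returns in $O(\log^2n)$ time the minimum weight of a perfect matching of the changed graph, or reports that none exists. The partner of any vertex in an optimal matching can then be found in $O(1)$ time. The construction is randomized and takes $O(n^{7+\eps})$ time. With high probability, the resulting structure is correct on all queries.
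\end{thm}

\begin{cor}\label{apps}
The same bounds hold for the following queries.
\begin{enumerate}[(a)]
\item The maximum weight of a matching in a bipartite graph after $f$ changes.
\item In an $n$-vertex directed graph without negative cycles: given disjoint vertex sets $S,T$ with $|S|=|T|\le f$ and at most $f$ failed vertices or edges, the minimum total length of $|S|$ vertex-disjoint paths from $S$ to $T$ that avoid the failures.
\item With $n$ replaced by the number $m$ of arcs, in a feasible flow network with integer capacities and supplies and real costs: the minimum cost of a flow after integer changes to capacities and supplies of total absolute value at most $f$.
\end{enumerate}
\end{cor}

With $|S|=1$, part (b) is an exact DSO for any fixed number of vertex failures in a directed graph. The hidden constants come from Ramsey's theorem and grow very rapidly with $f$ and $1/\eps$.

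The proof has two parts. The first is the restoration lemma (Lemma~\ref{restore}). Consider a shortest path $P$ in the residual graph after some deletions, and mark many of its vertices. If the original residual graph has shortcuts between the marks, then many of these shortcuts pass through one vertex. Reversing a suitable path through that vertex lowers an integer invariant, the \textsl{rank}, which starts at no more than $f$. Given any two of the surviving marks, the reversed path can be chosen from a short list. After at most $f$ reversals, the part of $P$ between two marks has become a shortest path.

The second part finds the pieces of $P$. We search the family of pieces by repeated tree partitioning, and an exchange argument discards all but $O(1)$ branches at each level. The exchange argument needs to know the deleted vertices on one side only. Its first application reduces a query to $O(\log n)$ problems in which only one side is specified at query time. Its second application reduces each of those to $O(\log n)$ table look-ups.

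\subsection{Related work}
Restoration lemmas originate with Afek et al.\ \cite{ABKCM}, who decomposed shortest paths under edge failures in undirected graphs into original shortest paths and edges; see also \cite{BW}. The idea of using such a lemma to bound the depth of a branching query algorithm is from \cite{DR}. Our exchange lemma is a form of the substitutes property of the assignment problem \cite{Shapley}, or of valuated matroid exchange \cite{DW}. A related phenomenon is the existence of sparse single-source preservers for disjoint paths \cite{Bilo}. Balanced hierarchical partitions of trees are classical \cite{Fred}. For an unbounded sequence of weight changes, there are conditional polynomial lower bounds \cite{HPS}.

\section{Preliminaries}
We use standard facts on shortest paths, matchings and flows \cite{Schrijver}. Constants in $O(\cdot)$ may depend on $f$ and $\eps$. Until Section~\ref{reductions}, a query only deletes vertices.

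\begin{itemize}
\item The model is the $\Omega(\log n)$-bit word RAM with constant-time addition, subtraction and comparison of weights. Vertices are numbered $1,\dots,2n$.

\item We assume that $G$ is complete, by giving missing edges a prohibitively large weight. A \textsl{fault set} $X$ contains the same number of vertices of each side, at most $f$. Let $M_X$ be the minimum-weight perfect matching of $G-X$, and let $\mu(X)$ be its weight.

\item Any edge set $M$ defines an orientation of $G$. An edge $e\in M$ points from $R$ to $L$ and costs $-\omega(e)$. An edge $e\notin M$ points from $L$ to $R$ and costs $\omega(e)$. The orientation is a \textsl{$j$-state} if $\sum_v|\deg_M(v)-1|\le 2j$ and $M$ has minimum weight among the edge sets with the same degrees. The latter holds exactly when there is no negative cycle. Reversing a shortest path in a $j$-state gives a $(j+1)$-state.

\item We assume that each $(f+2)$-state is the only state with its degrees; the appendix ensures this by perturbation. Thus, in an $(f+1)$-state, all cycles have positive cost and shortest paths are unique.

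\item Let $D$ be an $i$-state and $D'$ a $j$-state, with $i,j\le f+1$. The arcs of $D$ that are reversed in $D'$ contain no cycle, since it would be positive in both directions. Hence they decompose into at most $i+j$ arc-disjoint paths.

\item Let $D_X$ be the $f$-state defined by $M_X$, and let $d_X$ be its distance function. For $r\in R\setminus X$ and $l\in L\setminus X$,
\begin{equation}\label{augment}
\mu(X+r+l)=\mu(X)+d_X(r,l),
\end{equation}
and $M_{X+r+l}$ is obtained by switching $M_X$ along the shortest path from $r$ to $l$.

\item Vertices have distinct \textsl{priorities}. A \textsl{record} of a sequence of vertices is a vertex with higher priority than all earlier ones. We assume that every shortest path in every $f$-state, read from either end, has $O(\log n)$ records. Random priorities achieve this; see the appendix.
\end{itemize}

\section{Priced paths and the rank lemma}
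Let $D$ be a directed graph with arc costs $c$ and no negative cycle. \textsl{Prices} are two functions $a,b:V(D)\to[0,\infty]$. The \textsl{priced cost} of a path $Q$ from $u$ to $v$ is $a(u)+c(Q)+b(v)$. A path is \textsl{best} if its priced cost is negative and is the minimum over all paths.

\begin{defn}
Among all families of arc-disjoint paths, including the empty family, consider those of minimum total priced cost. The \textsl{rank} $\rk(D,a,b)$ is the least number of paths in such a family.
\end{defn}

\begin{lem}[The rank lemma]\label{rank}\leavevmode
\begin{enumerate}[(i)]
\item Raising prices does not increase the rank.
\item Reversing a best path, and negating the costs of its arcs, lowers the rank by one.
\item If there are $h$ arc-disjoint best paths, the rank is at least $h$.
\end{enumerate}
\end{lem}
\begin{proof}
Give the arcs of $D$ unit capacity. Add a source $s$, a sink $t$, and uncapacitated arcs $sv$ and $vt$ of costs $a(v)$ and $b(v)$. The rank is the least value of an $s$--$t$ flow of minimum cost.

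(i) Let $\phi$ and $\psi$ be optimal flows of least value for the lower and the higher prices, respectively. If $\psi$ has the larger value, a conformal decomposition of $\psi-\phi$ contains a simple $s$--$t$ path $Q$, and both $\phi+Q$ and $\psi-Q$ are flows. By optimality of $\phi$, the cost of $Q$ is nonnegative under the lower prices. Since $Q$ uses its two priced arcs forwards, the same holds under the higher prices. Then $\psi-Q$ contradicts the choice of $\psi$.

(ii) The rank is the number of negative augmentations made by the successive shortest path algorithm. That algorithm may start with the given path. It never uses an arc into $s$ or out of $t$, so the rest of its run is a run on the graph with that path reversed.

(iii) These $h$ paths together cost less than any family of fewer paths.
\end{proof}

\section{The restoration lemma}\label{sec:restore}
\begin{lem}[The restoration lemma]\label{restore}
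For any fixed $f$ and $\eps>0$, there are a constant $K=K(f,\eps)$ and a family $\mathcal P$ of $O(n^{2+\eps})$ undirected paths of $G$ with the following property. If $P$ is a shortest path in an $f$-state, then among any $K$ vertices of $P$ there are two such that the subpath of $P$ between them belongs to $\mathcal P$.
\end{lem}

It follows that $P$ is a concatenation of at most $2K$ edges and members of $\mathcal P$: take a decomposition with the fewest pieces and apply the lemma to every second breakpoint.

\subsection{Construction of the family}
Let $\kappa=\lceil n^\gamma\rceil\ge2$ for a small constant $\gamma>0$. Let $D$ be a state in which $s$ can reach $t$. Consider the tree of shortest paths into $t$, rooted at $t$, and let $\size(x)$ be the number of vertices in the subtree of $x$. The list $Y(D,s,t)$ consists of all vertices that can result from the following choices.
\begin{enumerate}[(1)]
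\item Choose $x$ on the path from $s$ to $t$ such that either $x=s$, or $\size(x)$ exceeds $1+1/\kappa$ times the size of the preceding vertex.
\item The descendants of $x$ of size at least $\size(x)/\kappa$, including $x$, form a tree with at most $\kappa$ leaves. Choose a leaf, and let $\Pi$ be the path from it to $t$.
\item Choose a power of two $\ell\le2n$, and a vertex $g$ of $\Pi$ that is $i\ell$ edges away from $x$ for some integer $0\le i\le2\kappa+2$.
\item Read $\Pi$ from $g$ in either direction, and choose a record.
\end{enumerate}
The four steps have $O(\kappa\log n)$, $O(\kappa)$, $O(\kappa\log n)$ and $O(\log n)$ options. Define $Z(D,s,t)=Y(\widehat D,t,s)$, where $\widehat D$ has every arc of $D$ turned around with its cost unchanged.

An \textsl{$(s,t)$-successor} of $D$ is obtained by reversing the shortest path from a vertex of $Y(D,s,t)$ to a vertex of $Z(D,s,t)$. For each pair $\{s,t\}$, consider all states reached from $D_\emptyset$ in at most $f$ steps, each step passing to an $(s,t)$-successor or a $(t,s)$-successor. From each such state, put the shortest paths from $s$ to $t$ and from $t$ to $s$ into $\mathcal P$, when they exist. Then $|\mathcal P|\le n^2(\kappa\log n)^{O(f)}$, which is $O(n^{2+\eps})$ for small enough $\gamma$.

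\subsection{The invariant}
Fix a shortest path $P$ in an $f$-state $F$. Let $F'$ be $F$ with $P$ reversed. Choose a vertex potential whose reduced costs $c$ are nonnegative on $F$ and zero on $P$. They are then nonnegative on $F'$ too. Throughout the rest of this section, all states carry the costs $c$. This changes neither their shortest paths nor the costs of their cycles, and reversing an arc still negates its cost. Write $\alpha^+=\max(\alpha,0)$.

\begin{defn}
A \textsl{frame of level $j$} consists of a $j$-state $D$, a set $W$ of vertices of $P$, and functions $\alpha,\beta:V(G)\to\mathbb R\cup\{\infty\}$ such that:
\begin{enumerate}[(F1)]
\item $\alpha(v)\le\alpha(u)+c(uv)$ and $\beta(u)\le c(uv)+\beta(v)$ for every arc $uv$ of $D$;
\item $\alpha\le0$ and $\beta\le0$ on $W$;
\item $\rk(D,\alpha^+,\beta^+)\le f-j$.
\end{enumerate}
\end{defn}

\begin{lem}\label{step}
For every $k$ there is $k'=k'(k,f,\gamma)$ such that every frame $(D,W,\alpha,\beta)$ of level $j$ with $|W|\ge k'$ satisfies one of the following.
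\begin{enumerate}[(a)]
\item The subpath of $P$ between some two vertices of $W$ is, in one direction, a shortest path of $D$.
\item There is a frame $(D',W',\alpha',\beta')$ of level $j+1\le f$ with $W'\subseteq W$ and $|W'|\ge k$. Moreover, any two vertices of $W'$ can be ordered as $(s,t)$ so that $D'$ is an $(s,t)$-successor of $D$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{restore} from Lemma~\ref{step}]
Let $W$ consist of the $K$ given vertices, and let $\alpha$ and $\beta$ be the distances from and to $W$ in $D_\emptyset$. The arcs of $D_\emptyset$ that are reversed in $F$ have $c\le0$, and all other arcs have $c\ge0$. The former decompose into at most $f$ paths, so $\rk(D_\emptyset,0,0)\le f$. By Lemma~\ref{rank}(i), we have a frame of level $0$.

For large $K$, Lemma~\ref{step} can be applied $f+1$ times. Outcome (b) occurs at most $f$ times, so outcome (a) occurs for some pair. That pair belongs to all earlier sets $W$, and therefore its subpath was put into $\mathcal P$.
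\end{proof}

\subsection{Proof of Lemma~\ref{step}}
Let $d$ denote distance in $D$. By (F3) and Lemma~\ref{rank},
\begin{equation}\label{few}
\text{no prices $a\ge\alpha^+$, $b\ge\beta^+$ admit $f+1$ arc-disjoint best paths.}
\end{equation}
We pass to a subsequence of $W$ several times, using Ramsey's theorem with a number of colors and a tuple size that depend only on $f$ and $\gamma$. The final sequence can be made as long as desired by choosing $k'$ large.

\paragraph{Step 1: ordering the vertices.}
The states $F$ and $F'$ direct the edges of $P$ oppositely. Hence each edge of $P$, as directed in $D$, is reversed in one of them. The arcs of $D$ reversed in $F$ and those reversed in $F'$ together form at most $4f+1$ paths, and all these arcs have $c\le0$. One of these paths, say $\Lambda$, contains many vertices $w_1,w_2,\dots$ of $W$, listed in their order on $\Lambda$. Thus $d(w_i,w_l)\le0$ for $i<l$.

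Suppose $d(w_i,w_l)=0$ for some $i<l$. Then $\Lambda[w_i,w_l]$ is a shortest path of $D$, and its reverse is a path of cost zero in $F$ or $F'$. That state also contains $P$, in one direction, at cost zero. Its costs are nonnegative, its cycles are positive and its shortest paths are unique. So the two paths between $w_i$ and $w_l$ coincide, and (a) holds.

From now on, assume that $d(w_i,w_l)<0$ whenever $i<l$. By (F2) the rank is positive, so $j<f$.

\paragraph{Step 2: common vertices.}
Let $U,V$ be two groups of terms of the sequence, with $U$ entirely before $V$. A \textsl{core} of $(U,V)$ is a vertex lying on the shortest path from $u$ to $v$ for all $u\in U$ and $v\in V$. Let $h=f+3$. We claim that if $|U|=|V|=fh$, then some subgroups of size $h$ have a core.

Choose $\delta>0$ such that $-d(u,v)-\delta>0$ on $U\times V$. For these weights, a maximum-weight matching between $U$ and $V$ is perfect. By Egerv\'ary's theorem, there are $a(u),b(v)\ge0$ with
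\[
a(u)+d(u,v)+b(v)\ge-\delta,
\]
and equality holds on the matched pairs. Set all other prices to $\infty$. By (F2), statement \eqref{few} applies to these prices.

Let $H$ be the union of all best paths. Its arcs are tight for $\phi(x)=\min_{u\in U}(a(u)+d(u,x))$. Also $\phi=a$ on $U$ and $\phi=-\delta-b$ on $V$. So every walk from $U$ to $V$ in $H$ is a best path. By \eqref{few} and Menger's theorem, at most $f$ arcs meet all of them. One of these arcs lies on the shortest paths of $h$ matched pairs. Any two of those paths can be recombined at this arc into another best path, so its tail is a core. This proves the claim.

Color each $2h$-tuple of terms according to whether its first and last $h$ terms have a core. By the claim, a long monochromatic subsequence has the color ``yes''. Discard $h$ terms at each end, so that smaller groups can be padded. Now \emph{any two groups of at most $h$ terms, one before the other, have a core.}

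\paragraph{Step 3: the shape of the trees.}
Let $T_l$ be the tree of shortest paths into $w_l$. For $p<q<l$, the lowest common ancestor of $w_p$ and $w_q$ in $T_l$ does not depend on $l$. Indeed, for two choices $l,l'$, it is the first common vertex of the paths from $w_p$ and $w_q$ to a core of $(\{w_p,w_q\},\{w_l,w_{l'}\})$. Denote it by $m(p,q)$.

For $p<q<r$, the two highest of $m(p,q),m(p,r),m(q,r)$ coincide. Pass to a subsequence in which all triples have the same pattern of equalities. The pattern $m(p,q)=m(q,r)\ne m(p,r)$ is impossible: it gives $m(2,3)=m(1,2)=m(2,4)$, while also requiring $m(2,3)\ne m(2,4)$. Three patterns remain.
\begin{itemize}
\item All $m(p,q)$ are equal. Let every $J_i$ be this vertex.
\item $m(p,q)=J_q$ depends only on $q$, and these vertices ascend with $q$.
\item $m(p,q)=J_p$ depends only on $p$, and these vertices descend with $p$.
\end{itemize}
Keep every second term and discard the last few. For retained $i<l$, the vertex $J_i$ is then the lowest common ancestor in $T_l$ of $w_i$ and a former neighbor of $w_i$ in the sequence. All $J_i$ with $i<l$ lie on one path to the root, which we call the \textsl{spine}.

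Let $S_i^l$ be the subtree of $T_l$ rooted at the child of $J_i$ towards $w_i$, or the empty set if $w_i=J_i$. In each pattern, $w_i$ meets every other term before $w_l$ at or above $J_i$, so $S_i^l$ contains no other such term. Consequently, \emph{for fixed $l$, the sets $S_i^l$ are pairwise disjoint and avoid the spine.}

The \textsl{class} of a positive integer $x$ is $\lfloor\log_\kappa x\rfloor$. Numbers of the same class differ by a factor less than $\kappa$. Color each pair $i<l$ by the classes of three numbers:
\begin{itemize}
\item $\size(J_i)$ in $T_l$;
\item $1+|S_i^l|$;
\item the number of vertices on the spine between $J_i$ and $J_l$, inclusive, in any later tree.
\end{itemize}
There are $O(1/\gamma)$ classes. Pass to a monochromatic subsequence. Then repeat this whole step in $\widehat D$, with the sequence reversed.

Truncate the sequence to $w_1,\dots,w_N$, where $N=2h+2k$. Let $o$ be a core of the first $h$ and the last $h$ terms. Let $W'$ consist of every second term among the $2k$ middle terms.

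\paragraph{Step 4: candidate endpoints.}
For each of the $f+1$ indices $2\le i\le h-1$, let $I_i$ be the segment of the spine from $J_i$ up to the higher of $J_{i-1}$ and $J_{i+1}$. It may be a single vertex. Let $y_i$ be its vertex of highest priority.

The top of $I_i$ is the lowest common ancestor of two of the first $h$ terms, so $y_i$ lies on the shortest path from $w_i$ to $o$. The shortest paths from $w_i$ to $y_i$ are pairwise arc-disjoint, since the sets $S_i^N$ are disjoint and avoid the spine, and the segments $I_i$ share no arcs.

We claim that $y_i\in Y(D,w_p,w_q)$ for all $w_p,w_q\in W'$ with $p<q$. Work in $T_q$ and take $x=J_p$. For one of $p'\in\{p-1,p+1\}$, both of which are less than $q$, the vertex $J_{p'}$ is at or below $x$. Hence
\[
\size(x)\ge|S_p^q|+\bigl(1+|S_{p'}^q|\bigr)>(1+1/\kappa)\,|S_p^q|,
\]
so $x$ is allowed in choice (1). Both ends of $I_i$ have size greater than $\size(x)/\kappa$, so some path $\Pi$ in choice (2) contains $I_i$.

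Suppose $I_i$ has $\nu$ vertices, and let $\ell$ be the power of two with $\ell\le\nu<2\ell$. Then $I_i$ contains a vertex $g$ whose number of edges from $x$ is a multiple of $\ell$. This number is less than $\kappa\nu+\nu<(2\kappa+2)\ell$, so $g$ is allowed in choice (3). Finally, $y_i$ is a record when $\Pi$ is read from $g$ towards it. This proves the claim.

Symmetrically, the last $h$ terms give $f+1$ vertices $z_i$. Each lies on the shortest path from $o$ to its term $w_i$ and belongs to every $Z(D,w_p,w_q)$.

\paragraph{Step 5: choosing the endpoints.}
Let $u=w_h$ and $v=w_{N-h+1}$. Put
\[
\lambda=d(u,o),\qquad\lambda'=d(o,v),\qquad\Delta=\lambda+\lambda'=d(u,v)<0.
\]
Note that $d(w_i,o)\le\lambda$ for $i\le h$. We claim that $d(y_i,o)\le\lambda$ for some $i$.

Otherwise, choose $0<\delta\le-\Delta$ with $\delta\le d(y_i,o)-\lambda$ for all $2\le i\le h-1$. For these $i$, set
\[
a(w_i)=\lambda-d(w_i,o),\qquad b(y_i)=d(y_i,o)-\lambda-\delta,
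\]
and set all other prices to $\infty$. These prices are nonnegative, $\alpha^+(w_i)=0$, and $b(y_i)\ge d(y_i,o)+\lambda'\ge\beta(y_i)$. Thus $a\ge\alpha^+$ and $b\ge\beta^+$. By the triangle inequality, every priced cost is at least $-\delta$. The $f+1$ arc-disjoint paths from $w_i$ to $y_i$ attain $-\delta$, contradicting \eqref{few}.

So some $y=y_i$ has $\theta:=\lambda-d(y,o)\ge0$. Moreover,
\[
\alpha(y)\le d(w_i,y)=d(w_i,o)-d(y,o)\le\theta.
\]
Symmetrically, some $z=z_{i'}$ has $\theta':=\lambda'-d(o,z)\ge0$ and $\beta(z)\le\theta'$. Let $Q$ be the shortest path from $y$ to $z$, and let $D'$ be $D$ with $Q$ reversed. By Step 4, $D'$ is a successor of $D$ for every pair in $W'$.

\paragraph{Step 6: the new frame.}
Define
\[
\alpha'(x)=\min\{d(u,x),\,\theta+d(y,x)\},\qquad
\beta'(x)=\min\{d(x,v),\,d(x,z)+\theta'\}.
\]
These functions satisfy (F1) in $D$ and are negative on $W'$. Also $\alpha'\ge\alpha$ and $\beta'\ge\beta$, by (F1), (F2) and Step 5.

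The shortest paths from $u$ and $w_i$ to $v$ and $w_{i'}$ all pass through $o$. Hence
\[
d(u,v)=\theta+d(y,v)=d(u,z)+\theta'=\theta+c(Q)+\theta'=\Delta.
\]
By the triangle inequality,
\begin{equation}\label{lower}
\alpha'(x)+d(x,x')+\beta'(x')\ge\Delta\qquad\text{for all }x,x'.
\end{equation}
Taking $(x,x')=(y,z)$ shows that $\alpha'(y)=\theta$ and $\beta'(z)=\theta'$. Both are nonnegative, so $Q$ is a best path for the prices $\alpha'^+,\beta'^+$. By Lemma~\ref{rank},
\[
\rk(D',\alpha'^+,\beta'^+)=\rk(D,\alpha'^+,\beta'^+)-1\le f-j-1.
\]
Taking $x=x'=z$ in \eqref{lower} gives $\alpha'(z)\ge\alpha'(y)+c(Q)$. Taking $x=x'=y$ gives $\beta'(y)\ge c(Q)+\beta'(z)$. So both inequalities of (F1) are tight on every arc of $Q$, and they remain true after $Q$ is reversed. This establishes (b).\qed

\section{The exchange lemma and the tree partition lemma}
For a function $\pi$ on vertices, write $\pi(Y)=\sum_{y\in Y}\pi(y)$.

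\begin{lem}[The exchange lemma]\label{exchange}
Let $S$ be a subset of one side of a weighted bipartite graph. Suppose that deleting any $j$-subset $Y$ of $S$ leaves a graph with a perfect matching, and let $\nu(Y)$ be the minimum weight of one. Let $A,N\subseteq S$ with $|A|=j-1$ and $|N|\ge j$, and let $\pi$ be a function on $N$.

If $h^*$ is the unique minimizer of $\pi(h)+\nu(A+h)$ over $h\in N\setminus A$, then $h^*$ belongs to every $j$-subset $Y$ of $N$ that minimizes $\pi(Y)+\nu(Y)$.
\end{lem}
\begin{proof}
Suppose $h^*\notin Y$. The symmetric difference of optimal matchings for $A+h^*$ and for $Y$ contains an alternating path from $h^*$ to some $h\in Y\setminus(A+h^*)$. Switching both matchings along it gives
\[
\nu(A+h)+\nu(Y-h+h^*)\le\nu(A+h^*)+\nu(Y).
\]
Add $\pi(h^*)+\pi(Y)$ to both sides. Since $h$ is strictly worse than $h^*$, the set $Y-h+h^*$ is strictly better than $Y$, a contradiction.
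\end{proof}

The useful feature is that $Y$ does not depend on $A$.

In a rooted tree, let $C$ be a nonempty set of non-root nodes. Its \textsl{entries} are the members whose parent is outside $C$. We call $C$ a \textsl{cluster} if all entries have the same parent, the \textsl{anchor} of $C$.

\begin{lem}[Tree partition]\label{partition}
A cluster of $c\ge2$ nodes can be partitioned into two clusters of at most $3c/4$ nodes each.
\end{lem}
\begin{proof}
In the tree formed by the cluster and its anchor, take a lowest node with at least $c/4$ proper descendants. Each subtree of one of its children has fewer than $c/4+1$ nodes. Collect such subtrees until they contain at least $c/4$ nodes. If $c\le4$, exactly one node is collected. Otherwise fewer than $c/2+1\le3c/4$ are. The collected nodes form a cluster, and so do the others.
\end{proof}

\section{Searching for an augmenting path}\label{search}
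From now on, costs are again defined by $\omega$. Paths are simple and have a designated start, which may lie on either side.

For a path $x$ with $|x|$ edges, let $\sigma(x)$ be the edge vector with $-1$ on its first, third, fifth, \dots\ edges and $+1$ on its other edges. Let $\cost(x)=\langle\omega,\sigma(x)\rangle$. We call $x$ even or odd according to $|x|$, and write $x^-$ for its longest even prefix.

Given a fault set $X$, the path $x$ is \textsl{valid} if its odd-numbered edges belong to $M_X$. Valid paths starting in $R$ are the directed paths of $D_X$ starting in $R$. Valid paths starting in $L$ are the directed paths ending in $L$, read backwards. In both cases $\cost(x)$ is the cost in $D_X$. We use the same terminology for walks. A \textsl{target} is an odd valid path that is a shortest path of $D_X$.

A \textsl{bundle} is a set of even paths with a common start. We will store a collection of bundles, and the search will use a procedure of the following kind.

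\begin{defn}
A \textsl{selector} for a target $P$ takes a stored bundle $H$ and returns at most $f$ of its members. It must satisfy the following guarantee. Suppose that $H$ starts at the end of an even prefix of $P$, that all members of $H$ are valid, and that some member is a prefix of the rest of $P$. Then the longest such member is among those returned.
\end{defn}

\subsection{Data structure}
Apply Lemma~\ref{restore} with $\eps/4$ in place of $\eps$. For each vertex $u$, take the paths of $\mathcal P$ having $u$ as an endpoint, and read them from $u$. Form a tree $\mathcal T_u$, ordered by the prefix relation, with the following nodes:
\begin{itemize}
\item these paths, and the trivial path at $u$, which is the root;
\item every prefix at which two of these paths diverge;
\item every one-edge extension of such a prefix along one of these paths.
\end{itemize}
The trees have $O(n^{2+\eps/4})$ nodes in total. If a node has several children, each extends it by one edge.

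A node is \textsl{open} if it is odd and has several children. All children of a valid open node are valid. A node that is not open has at most one valid child: it either has at most one child, or is even and can be extended validly only by a matching edge.

The non-root nodes of $\mathcal T_u$ form a cluster. Split it recursively by Lemma~\ref{partition}, down to single nodes. This gives a binary hierarchy of depth $O(\log n)$. The \textsl{ports} of a cluster with anchor $x$ are its entries if $x$ is open, and the single path $x^-$ otherwise. All ports are even.

Let $\tau=\lceil(\eps/(24f))\log_2n\rceil$. The \textsl{stored bundles} are of two kinds.
\begin{itemize}
\item For each cluster $C$, and each set of at most $6f$ clusters at most $\tau$ levels below $C$ in the hierarchy, the union of their ports. Here $C$ itself is allowed. The bundle is addressed by $C$ and the relative positions of these clusters.
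\item For each edge $uv$, in each direction, the \textsl{star} $\{(u,v,h):h\ne u\}$.
\end{itemize}
There are $O(n^{2+\eps/2})$ stored bundles. The \textsl{stored paths} are the tree nodes $x$, their prefixes $x^-$, and all single edges. We keep the following tables.
\begin{enumerate}[(i)]
\item The trees and hierarchies, and the end, length, cost and longest even prefix of every stored path.
\item For stored paths $x,x'$, the sum of $\sigma(x')$ over the odd-numbered edges of $x$. Also, the number of odd-numbered edges of $x$ in $M_\emptyset$.
\item For a stored path $x$ and a vertex $v$, the integer $\sum_{v'}\sigma(x)_{vv'}\cdot v'$. Also, the child of $x$ that extends it by $v$, if there is one.
\item For a cluster and a stored path, whether the path is an entry and whether it is a port.
\end{enumerate}
These tables take $O(n^{4+\eps})$ space.

A \textsl{short description} of $M_X$ writes its incidence vector as that of $M_\emptyset$ plus $O(1)$ terms $\pm\sigma(x)$, with each $x$ stored. Given a short description, table (ii) tests the validity of a stored path in $O(1)$ time. Table (iii) finds the partner of a vertex, or shows that it has none, in $O(1)$ time. Members of stars may be used in short descriptions, because $\sigma(u,v,h)=\sigma(u,v)-\sigma(v,h)$.

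\subsection{Query algorithm}
\begin{lem}\label{find}
Suppose we are given a short description of $M_X$, the start of an unknown target $P$, and a selector for $P$. With $O(\log n)$ selector calls and $O(\log n)$ further time, we can list $O(1)$ odd valid walks from this start, one of which is $P$. Each is given as a concatenation of $O(1)$ stored paths and members of stars.
\end{lem}
\begin{proof}
Let $u$ be the end of an even prefix of $P$, and let $P'$ be the rest of $P$. We first find $O(1)$ candidates for the longest node of $\mathcal T_u$ that is a prefix of $P'$.

Define the \textsl{trace} of $P'$ by descending from the root, as long as the current node is a prefix of $P'$. From an open node, move to the child that is a prefix of $P'$. From any other node, move to its valid child. Stop if the required child does not exist. Let $x^*$ be the last node reached. Every node that is a prefix of $P'$ lies on the trace, so the longest one is $x^*$ or its parent. We always include the root among the candidates, and may therefore assume that $x^*$ is not the root.

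Call a cluster \textsl{live} if it has a valid entry. This can be tested in $O(1)$ time, and all ports of a live cluster are valid. Any cluster containing $x^*$ is live.

\medskip\noindent\textbf{Claim.} \emph{In a family of disjoint live clusters, suppose $C^*$ contains $x^*$. Then some port of the family is a prefix of $P'$, and the longest such port is a port of $C^*$.}

\medskip
The trace enters $C^*$ from its anchor $a$, which is a prefix of $P'$, and stays in $C^*$ afterwards. So $C^*$ has a port that is a prefix of $P'$ and is at least as long as $a^-$.

Suppose another cluster $C$ has a port that is a prefix of $P'$. Then $C$ has an entry on the trace. If its anchor $x$ is open, the port is that entry. Otherwise $x$ is valid and $x^-$ is a prefix of $P'$. Since $P'$ is odd and valid, it continues after $x^-$ by the matching edge. Hence $x$ is a prefix of $P'$, and its valid child is on the trace.

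This entry is outside $C^*$, so it is a prefix of $a$. The port of $C$ is an even prefix of the entry, and hence a prefix of $a^-$. The claim follows.

\medskip
An \textsl{epoch} starts with a single cluster and repeats the following steps $\tau$ times.
\begin{enumerate}[(1)]
\item Replace each current cluster of more than one node by its two parts.
\item Discard the clusters that are not live.
\item Call the selector on the union of the ports, and keep only the clusters with a returned port.
\end{enumerate}
A path $y$ is a port of at most three disjoint live clusters. One may contain $y$, one may have the non-open anchor $y$, and one may have as its non-open anchor $y$ extended by a matching edge. So at most $3f$ clusters survive step (3), and at most $6f$ are present after step (1). In particular, every bundle passed to the selector is stored. By the claim, the cluster containing $x^*$ survives.

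Start with the top cluster. After each epoch, start a separate epoch from every survivor. After $O(1)$ rounds of epochs, all clusters are single nodes. This gives $O(1)$ candidates for $x^*$, using $O(\log n)$ selector calls.

A \textsl{phase} from $u$ runs this search, and then branches over the valid paths $x^-$, where $x$ is a candidate or its parent. It appends $x^-$ to the current walk. Let $u'$ be the end of $x^-$ and let $v$ be its partner; if there is no partner, the branch stops. The phase outputs the current walk followed by $u'v$. It also calls the selector on the star of $u'v$. For each returned member, it appends that member and starts a new phase from its end. We stop at depth $K$, so there are $O(1)$ phases in total.

Consider the branch that always chooses the longest node that is a prefix of the rest of $P$. Either its phase outputs $P$, or the star contains the next two edges of $P$, and the selector returns them. Let $u_1,u_2,\dots$ be the starts of the phases on this branch. Each $u_{i+1}$ lies strictly beyond the end of every even subpath of $P$ that starts at $u_i$, runs forwards and belongs to $\mathcal P$. Thus no two of the $u_i$ bound a member of $\mathcal P$. By Lemma~\ref{restore}, there are fewer than $K$ of them, so this branch outputs $P$.
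\end{proof}

\section{An oracle for vertex deletions}
It remains to construct selectors. Call a bundle an $R$-bundle or an $L$-bundle according to the side on which its members start and end.

\subsection{Data structure}
Let $\eta_R\gg\eta_L>0$ be formal infinitesimals, implemented as two further coordinates in lexicographic comparisons. A member $x$ of an $R$-bundle that ends at vertex number $h$ has \textsl{price}
\[
\cost(x)-\eta_R\,(2n|x|+h).
\]
For $L$-bundles, use $\eta_L$ instead. Ties are thereby broken in favor of longer paths, and members with different ends have different infinitesimal terms.

Let $\Ends(H)$ be the set of ends of members of $H$. For $h\in\Ends(H)$, fix a member of minimum price that ends at $h$. Call it the \textsl{representative} of $h$, and denote its price by $\pi_H(h)$. For an $R$-bundle $H$ and $B\subseteq L$ with $|B|\le|\Ends(H)|$, define
\begin{equation}\label{nu}
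\nu_H(B)=\min\{\pi_H(Y)+\mu(Y\cup B):\ Y\subseteq\Ends(H),\ |Y|=|B|\}.
\end{equation}
This is the minimum weight of a perfect matching after deleting $B$ from an enlarged graph. The enlarged graph has $|B|$ new vertices on side $L$, each joined to every $h\in\Ends(H)$ with weight $\pi_H(h)$. So Lemma~\ref{exchange} applies to $\nu_H$.

We add two tables.
\begin{enumerate}[(i)]
\setcounter{enumi}{4}
\item For each stored bundle and vertex, the representative and its price, if they exist.
\item For each stored $R$-bundle $H$, stored $L$-bundle $H'$ and $j\le\min(f,|\Ends(H)|)$, a $j$-subset $B$ of $\Ends(H')$ minimizing $\pi_{H'}(B)+\nu_H(B)$. If $|\Ends(H')|<j$, we store all of $\Ends(H')$.
\end{enumerate}
Every entry has constant size, so the total space is $O(n^{4+\eps})$.

\subsection{Query algorithm}
\begin{lem}\label{oneside}
Given a stored $R$-bundle $H$ and $B\subseteq L$ with $|B|\le\min(f,|\Ends(H)|)$, a minimizer $Y$ in \eqref{nu} can be found in $O(\log n)$ time.
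\end{lem}
\begin{proof}
Process the vertices of $B$ one at a time. Suppose $B'$ consists of the first $j-1$ of them. Suppose also that we have a minimizer $Y'$ for $B'$ and a short description of $M_X$, where $X=Y'\cup B'$.

Problem \eqref{nu} is a minimum-cost flow problem in $D_\emptyset$ with unit capacities. It has unit demands on $B$ and a new source with an arc of cost $\pi_H(h)$ to each $h\in\Ends(H)$. One shortest augmentation therefore gives, for every $l\in L\setminus B'$,
\[
\nu_H(B'+l)=\nu_H(B')+\rho(l),\qquad
\rho(l)=\min_{h\in\Ends(H)\setminus Y'}\bigl(\pi_H(h)+d_X(h,l)\bigr).
\]
Let $b$ be the next vertex of $B$. The vertex $h$ attaining $\rho(b)$ is unique, because of the $\eta_R$ terms. Let $P$ be the shortest path from $h$ to $b$, read backwards from $b$.

We claim that returning the representatives of the set stored for $(H,H',j)$ is a selector for $P$. Let $H'$ satisfy the hypotheses of the selector guarantee, and let $l'$ be its start. If a member $x$ ends at $l\notin B'$, then
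\[
\cost(x)+\rho(l)\ge\rho(l').
\]
The rest of $P$ is the unique walk attaining $\rho(l')$. So equality holds exactly when $x$ is a prefix of the rest of $P$. The $\eta_L$ terms favor the longest such member $x^*$. Hence $x^*$ is the representative of its end, and that end is the unique minimizer of $\pi_{H'}(l)+\nu_H(B'+l)$. By Lemma~\ref{exchange}, the end belongs to the stored set.

This selector takes $O(1)$ time. Run Lemma~\ref{find}. Among the listed walks that end at some $h\in\Ends(H)$, choose the one minimizing its cost plus $\pi_H(h)$. It is $P$. Add its end to $Y'$ and its pieces to the short description. There are at most $f$ rounds.
\end{proof}

\begin{lem}\label{twosides}
For every fault set $X$, the value $\mu(X)$ and a short description of $M_X$ can be computed in $O(\log^2n)$ time.
\end{lem}
\begin{proof}
Delete one pair of vertices at a time. Suppose we have a short description for a fault set $X'$, and the next pair is $r\in R$, $l\in L$. Put $A=X'\cap R$ and $B=(X'\cap L)+l$. By \eqref{augment}, we need the shortest path $P$ from $r$ to $l$ in $D_{X'}$.

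The selector is as follows. If $|\Ends(H)|\le|B|$, it returns all representatives. Otherwise it applies Lemma~\ref{oneside} to $(H,B)$ and returns the representatives of the resulting set $Y$.

Let $H$ satisfy the hypotheses of the selector guarantee, and let $r'$ be its start. A member $x$ that ends at $h\notin A$ satisfies
\[
\cost(x)+d_{X'}(h,l)\ge d_{X'}(r',l),
\]
with equality exactly when $x$ is a prefix of the rest of $P$. So the longest such member is the representative of its end $h^*$. By \eqref{augment}, $h^*$ is the unique minimizer of $\pi_H(h)+\mu((A+h)\cup B)$. In the first case its representative is returned. In the second, Lemma~\ref{exchange} applied in $G-B$ shows that $h^*\in Y$.

The selector takes $O(\log n)$ time, so Lemma~\ref{find} runs in $O(\log^2n)$ time. The cheapest listed walk that ends at $l$ is $P$. Add its cost to the current optimum and its pieces to the short description.
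\end{proof}

\section{Edge changes, paths and flows}\label{reductions}
The reductions below use Lemma~\ref{twosides} with a larger constant $f$ and a smaller $\eps$. To \textsl{park} a new vertex, attach to it a private neighbor of degree one by an edge of weight zero. A parked vertex must be matched to that neighbor. Deleting the neighbor activates it.

\begin{proof}[Proof of Theorem~\ref{main}]
A weight change is a deletion followed by an insertion. For insertions, try every matching among the inserted edges, delete its endpoints and add its weight. So it suffices to handle edge deletions.

Write the vertices of $R$ as strings of length $p=O(1)$ over an alphabet of size $\lceil n^{1/p}\rceil$. A \textsl{filter} is a set of at most $f$ pairs (position, symbol). It admits the strings that agree with none of its pairs. For each $l\in L$ and each filter, add a parked copy of $l$ that keeps only the edges to admitted vertices. The graph now has $O(n^{1+f/p})$ vertices.

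For each deleted edge $lr$ with $l$ not deleted, guess a position, and put the symbol of $r$ at that position into a filter for $l$. Delete $l$ and activate its copy for this filter. Every guess excludes all deleted edges. Some guess preserves an optimal matching, since the partner of $l$ differs from $r$ in some position. There are at most $p^f$ guesses, and we return the best result. Taking $p$ large gives the stated space bound. The construction time is analyzed in the appendix.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{apps}]
(a) Take $G$ and a copy with the sides exchanged. Negate all weights, and join each vertex to its copy with weight zero. Apply each change to both copies. The minimum weight of a perfect matching is $-2$ times the answer.

(b) Create $v^{\rm out}\in L$ and $v^{\rm in}\in R$ for every vertex $v$, and join them with weight zero. Represent an arc $uv$ by the edge $u^{\rm out}v^{\rm in}$. Delete $s^{\rm in}$ for $s\in S$ and $t^{\rm out}$ for $t\in T$. Delete the failed edges and both copies of each failed vertex, which we may assume is outside $S\cup T$. Perfect matchings correspond to disjoint paths from $S$ to $T$ together with disjoint cycles, and the cycles cannot lower the weight.

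(c) Fix an optimal integral flow $x$. If the changed instance is feasible, take an optimal integral flow $x'$ closest to $x$, and decompose $x'-x$ conformally into unit paths and cycles. Each cycle must use forwards an arc saturated by $x$ under the old capacities, or backwards an arc saturated by $x'$ under the new ones. Otherwise it has nonnegative cost and can be removed from $x'$. Hence the number of paths and cycles is at most the total change, and $|x'_e-x_e|\le f$ on every arc.

Fix $\max(0,x_e-f)$ units on each arc $e$, and adjust the supplies. Represent the further units, up to $\min(x_e+f,\text{capacity of }e)$, by unit arcs. A unit arc $uv$ becomes a vertex of $L$, joined to the copies of $u$ with weight zero and to the copies of $v$ with its cost. The number of copies of $v$ in $R$ is the number of unit arcs leaving $v$ minus its adjusted supply; a negative number means infeasibility. Perfect matchings now correspond to flows. The graph has $O(m)$ vertices, and a query adds or removes $O(f)$ of them. We park in advance the $O(m)$ vertices that a query might add.
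\end{proof}

\section{Concluding remarks}
The family in Lemma~\ref{restore} has almost quadratic size. The oracle is larger because its tables are indexed by pairs of stored objects, and we do not know whether $n^{2+o(1)}$ space is possible. The dependence on $f$ is also open: our proof gives no reasonable bound on it. Finally, the query algorithm treats the two sides of the graph separately, so matchings in general graphs will need a further idea.

\appendix
\section{Preprocessing algorithm}
\paragraph{Random choices.}
Give each edge an independent uniform secondary weight in $\{1,\dots,n^C\}$, for a large constant $C=C(f)$, and compare weights lexicographically. This is equivalent to a sufficiently small real perturbation. The infinitesimals $\eta_R,\eta_L$ come after the secondary weights in the order.

The $(f+2)$-states have $n^{O(f)}$ possible degree vectors. For each vector, apply the isolation lemma \cite{MVV} to the edge sets of minimum primary weight. The secondary minimum fails to be unique with probability at most $n^{2-C}$. A union bound gives the uniqueness assumption.

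Choose the priorities as a uniformly random permutation. On a fixed path, the number of records is a sum of independent indicators with mean at most $1+\ln(2n)$. The $f$-states have $n^{O(f)}$ shortest paths in total. A Chernoff bound and a union bound give $O(\log n)$ records on all of them with high probability. No other randomness is used.

\paragraph{Construction time.}
Section~\ref{sec:restore} specifies $O(n^{2+\eps/4})$ states explicitly. The shortest path trees and lists needed for each take $O(n^3)$ time by the Bellman--Ford algorithm. The trees $\mathcal T_u$ and their hierarchies are then built directly from the listed paths.

Each stored path has $O(n)$ edges and each stored bundle has $O(n)$ members. So an entry of tables (i)--(v) takes at most $O(n^2)$ time. An entry of table (vi) is an assignment problem on $G$ with $j$ extra vertices on each side, which takes $O(n^3)$ time. There are $O(n^{4+\eps})$ entries, and the total time is $O(n^{7+\eps})$.

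\begin{thebibliography}{99}
\bibitem{ABKCM} Y. Afek, A. Bremler-Barr, H. Kaplan, E. Cohen and M. Merritt. Restoration by path concatenation: fast recovery of MPLS paths. \emph{Distributed Computing} 15, 2002.
\bibitem{BK} A. Bernstein and D. Karger. A nearly optimal oracle for avoiding failed vertices and edges. STOC 2009.
\bibitem{Bilo} D. Bil\`o, G. D'Angelo, L. Gual\`a, S. Leucci, G. Proietti and M. Rossi. Finding single-source shortest $p$-disjoint paths: fast computation and sparse preservers. arXiv:2106.12293.
\bibitem{BW} G. Bodwin and L. Wang. Improved shortest path restoration lemmas for multiple edge failures: trade-offs between fault-tolerance and subpaths. SODA 2025.
\bibitem{BS} J. van den Brand and T. Saranurak. Sensitive distance and reachability oracles for large batch updates. FOCS 2019.
\bibitem{CKS} K. Choudhary, A. Kumar and L. Saggi. Sensitivity oracles for matroid packing, matroid covering, and matching problems with applications. arXiv:2609.01283.
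\bibitem{DTCR} C. Demetrescu, M. Thorup, R. A. Chowdhury and V. Ramachandran. Oracles for distances avoiding a failed node or link. \emph{SIAM J. Comput.} 37, 2008.
\bibitem{DG} D. Dey and M. Gupta. Nearly optimal fault tolerant distance oracle. STOC 2024.
\bibitem{DW} A. Dress and W. Wenzel. Valuated matroids. \emph{Advances in Mathematics} 93, 1992.
\bibitem{DP} R. Duan and S. Pettie. Dual-failure distance and connectivity oracles. SODA 2009.
\bibitem{DR} R. Duan and H. Ren. Maintaining exact distances under multiple edge failures. STOC 2022.
\bibitem{DZ} R. Duan and T. Zhang. Improved distance sensitivity oracles via tree partitioning. WADS 2017.
\bibitem{Fred} G. N. Frederickson. Data structures for on-line updating of minimum spanning trees, with applications. \emph{SIAM J. Comput.} 14, 1985.
\bibitem{HT} K. Harada \textcircled{r} T. Terao. A simple optimal algorithm for directed multi-failure replacement paths. arXiv:2611.29061.
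\bibitem{HPS} M. Henzinger, A. Paz and S. Schmid. On the complexity of weight-dynamic network algorithms. arXiv:2105.13172.
\bibitem{KSD} G. A. Korsah, A. Stentz and M. B. Dias. The dynamic Hungarian algorithm for the assignment problem with changing costs. Technical report CMU-RI-TR-07-27, 2007.
\bibitem{Leonard} H. B. Leonard. Elicitation of honest preferences for the assignment of individuals to positions. \emph{J. Political Economy} 91, 1983.
\bibitem{MSYY} K. Morita, S. Shiroshita, Y. Yamaguchi and Y. Yokoi. Fast primal-dual update against local weight update in linear assignment problem and its application. arXiv:2208.11325.
\bibitem{MVV} K. Mulmuley, U. Vazirani and V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica} 7, 1987.
\bibitem{Schrijver} A. Schrijver. \emph{Combinatorial Optimization: Polyhedra and Efficiency}. Springer, 2003.
\bibitem{Shapley} L. S. Shapley. Complements and substitutes in the optimal assignment problem. \emph{Naval Research Logistics Quarterly} 9, 1962.
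\end{thebibliography}

\end{document}
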